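# Higher property (T) for Banach spaces: a proof of the Bader–Sauer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader and Sauer conjectured that a lattice in a simple group of rank $r$ has no cohomology in degrees below $r$ with coefficients in any isometric representation, without invariant vectors, on a super-reflexive Banach space. We prove this for all Banach spaces of nontrivial type. We also complete the proof of Lafforgue's strong Banach property (T) for all higher rank groups and their lattices.

## 1. Introduction

A *simple group* means one of the following:

* a connected noncompact real Lie group with simple Lie algebra and finite centre;
* the group of points of an isotropic, simply connected, almost simple algebraic group over a finite extension of $\mathbb Q_p$.

Its split rank is $r$, and $\ell$ is the word length for a compact generating set. Banach spaces are complex and representations are strongly continuous. A class $\mathcal E$ of Banach spaces has *nontrivial type* if its members have a common Rademacher type greater than $1$, with a common constant. Every super-reflexive space has nontrivial type.

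**Conjecture** (Bader–Sauer [BS2, Conjecture 7]). *Let $\Gamma$ be a lattice in a simple group of rank $r$. If $\Gamma$ acts by linear isometries on a super-reflexive space $V$ and $V^\Gamma=0$, then $H^j(\Gamma,V)=0$ for $j<r$.*

The case $r=1$ is trivial. Our connectedness conventions are discussed at the end of Section 6.

### Previous results

Degree one is the conjecture of Bader, Furman, Gelander and Monod [BFGM]. It was proved by Lafforgue [La] and Liao [Li] over non-Archimedean fields, and by Oppenheim [O2] and de Laat–de la Salle [LS2] over $\mathbb R$.

In higher degrees, Bader and Sauer [BS1] completed the unitary case. Bader, Bader, Bader and Sauer [BBBS] recently proved the statement for $L^q$-spaces, $1\le q<\infty$, and a version for noncommutative $L^q$-spaces is announced in [BS2]. Oppenheim [O1] obtained vanishing for certain Banach spaces and sufficiently thick buildings. To my knowledge, the conjecture was open in every degree $j\ge2$.

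Lafforgue [La] also asked whether real higher rank groups have *strong* property (T) for all classes of nontrivial type, as non-Archimedean ones do [La, Li]. De la Salle [dlS] calls this the main open problem on the subject. It was known under extra assumptions on the spaces [LS1, dlS], and Yao [Y] has just proved it for $\mathrm{SL}_3(\mathbb R)$ and its lattices. Combined with [dlS, Theorem 1.5], Yao's estimate covers the simple Lie algebras containing $\mathfrak{sl}_3(\mathbb R)$. This leaves out, for example, $\mathrm{Sp}_4(\mathbb R)$, $\mathrm{SO}_0(2,n)$ and $\mathrm{SU}(2,n)$ for $n\ge3$, and their covers.

### New results

**Theorem A.** *Let $G$ be a simple group of rank $r\ge2$, and let $\mathcal E$ have nontrivial type.*

1. *Let $H$ be $G$ or a cocompact lattice in $G$. There is $s>0$ with the following property. If $\pi$ is a representation of $H$ on $V\in\mathcal E$ with $\sup_h e^{-s\ell(h)}\|\pi(h)\|<\infty$ and $V^H=0$, then $H_c^j(H,V)=0$ for $j<r$, and $H_c^r(H,V)$ is Hausdorff.*
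2. *The same conclusion holds for every lattice $\Gamma<G$ and every isometric representation on $V\in\mathcal E$ with $V^\Gamma=0$.*

*In particular, the Bader–Sauer conjecture is true.*

**Theorem B.** *Let $G$ be a finite product of groups, each of which is a connected real simple Lie group of rank at least $2$ with arbitrary centre, or a connected almost simple algebraic group of rank at least $2$ over a non-Archimedean local field. Then $G$ and all its lattices have strong property (T) with respect to every class of nontrivial type.*

Both theorems rest on exponential decay of smoothed matrix coefficients (Theorem 4.1). The passage to cohomology needs no assumption on the Banach space. A *test function* is a compactly supported smooth function on $G$, where smooth means locally constant in the $p$-adic case.

**Theorem C.** *Let $G$ be a simple group of rank $r$, and let $\pi$ be a representation on any Banach space $V$. Suppose that for all test functions $\psi,\phi$ and all $k$,*
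$$\sup_{g\in G}\ \ell(g)^k\,\|\pi(\psi)\pi(g)\pi(\phi)\|<\infty .$$
*Then $H^j_c(G,V)=0$ for $j<r$, and $H^r_c(G,V)$ is Hausdorff.*

### Method and credit

The iteration in Section 2 resembles the key idea of Chang, Jiao, Osękowski and Wu [CJOW]. They replace interpolation with Hilbert space by one inequality on a block of two tiles, iterated without loss through successive tilings of the phase plane. Their two-point inequality says that the averaging $2\times2$ Fourier matrix is a strict contraction on $\ell_2^q(E)$.

Section 2 runs a similar iteration on blocks of $b$ tiles, with the character $e^{ixy}$ replaced by a group of isometries $\rho(xy)$. I do not claim the resulting estimate as new. Essentially equivalent ones were obtained by fast Fourier factorization in [La] and [Y], and related iterations occur in [O2, LS2].

The new steps are the following two.

* Section 3 uses the estimate to spread almost invariance from one root group to all of $G$. This is a quantitative form of the arguments of Mautner and Howe–Moore.
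* Section 5 pushes chains of dimension below $r$ towards infinity at polynomial cost. This is related to higher divergence [BF]. For admissible modules, the link between decay and vanishing is classical [BW, Chapter V].

The passage to non-uniform lattices follows [BS1].

By restriction of scalars, we take the ground field $\mathbb F$ to be $\mathbb R$ or $\mathbb Q_p$.

## 2. Iteration in the phase plane

Write $\mathbb E$ for an average and $B_R=\{x\in\mathbb F:|x|\le R\}$. By Bourgain's theorem [Bou] (see also [Y, Theorem 2.2]), there are numbers $\varepsilon_b\to0$ such that
$$\mathbb E_m\big\|\mathbb E_k\,e^{2\pi imk/b}v_k\big\|^2\le\varepsilon_b^2\,\mathbb E_k\|v_k\|^2 \tag{2.1}$$
for all $E\in\mathcal E$ and $v_k\in E$. Here $m$ and $k$ range over $\{0,\dots,b-1\}$.

This is all we use about $\mathcal E$. We therefore enlarge $\mathcal E$ to the class of all spaces satisfying (2.1). It is then closed under subspaces, duals, ultrapowers and $E\mapsto L^2(\mu;E)$. Replacing $v_k$ by $e^{iku}v_k$ and averaging in $u$ gives
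$$\frac1{2\pi}\int_0^{2\pi}\|\mathbb E_k\,e^{iku}v_k\|^2\,du\le\varepsilon_b^2\,\mathbb E_k\|v_k\|^2. \tag{2.2}$$

**Proposition 2.1.** *There are $C>0$ and $0<\alpha<1$, depending only on $\mathcal E$ and $\mathbb F$, with the following property. Let $\rho$ be an isometric representation of $\mathbb F$ on $E\in\mathcal E$. For $S,T>0$, $z\in\mathbb F$ and continuous $f:B_T\to E$ with $\|f\|_\infty\le1$,*
$$\mathbb E_{y\in B_S}\big\|\mathbb E_{x\in B_T}\,\rho(xy)(\rho(z)-1)f(x)\big\|\le C\Big(\frac{|z|}{ST}\Big)^\alpha .$$

After rescaling $\rho$, $x$ and $y$, we may assume $z=1$ and $S=1$.

*Proof for $\mathbb F=\mathbb R$.* The spectrum of a bounded function is the support of its Fourier transform, normalized so that $e^{i\omega u}$ has spectrum $\{\omega\}$. For a closed set $J$, let $E(J)$ be the closed invariant subspace of vectors whose orbit maps have spectrum in $J$.

We use Bernstein's inequality: if $\Phi$ has spectrum in $[-\sigma,\sigma]$, then $\|\Phi'\|_q\le\sigma\|\Phi\|_q$ for $q=2,\infty$. It holds in every Banach space, because M. Riesz's interpolation formula writes $\Phi'$ as a combination of translates of $\Phi$ with total mass $\sigma$. Applied to $e^{-iu}\rho(u)v$, it gives
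$$\|\rho(u)v-e^{iu}v\|\le\eta|u|\,\|v\|\qquad\text{for } v\in E_0:=E([1-\eta,1+\eta]). \tag{2.3}$$
Fix $b\ge4$ with $6\sqrt\pi\,\varepsilon_b\le1/6$, and put $\eta=1/(6b)$.

*Step 1: one block.* Let $\Phi_0,\dots,\Phi_{b-1}\in L^2(\mathbb R;E_0)$ have spectrum in $[-3,3]$. We claim that
$$\big\|\mathbb E_k\,\rho(ky)\Phi_k(y)\big\|_{L^2(dy)}\le\tfrac12\max_k\|\Phi_k\|_2. \tag{2.4}$$
Normalize the maximum to be $1$. Partition $\mathbb R$ into intervals $J$ of length $1/18$, with left endpoints $y_J$. Replace each $\Phi_k$ by its mean on each $J$. By the Poincaré and Bernstein inequalities, this costs at most $3/18=1/6$.

Put $v_{k,J}=\rho(ky_J)\mathbb E_J\Phi_k$, so that $\sum_J\|v_{k,J}\|^2\le18$. On $J$ our function is now $\mathbb E_k\rho(k(y-y_J))v_{k,J}$. By (2.3), replacing $\rho(k(y-y_J))$ by $e^{ik(y-y_J)}$ costs at most $\eta b=1/6$. By (2.2), what remains has norm at most $(36\pi)^{1/2}\varepsilon_b\le1/6$. This proves (2.4).

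*Step 2: iteration.* Suppose $f$ takes values in $E_0$. For an interval $I\subset B_T$ with left endpoint $x_I$ and length $|I|\ge1$, set
$$\Phi_I(y)=\frac{\sin y}{y}\;\mathbb E_{x\in I}\,\rho((x-x_I)y)f(x).$$
Then $\|\Phi_I\|_2\le\sqrt\pi$, and $\Phi_I$ has spectrum in $[-3|I|,3|I|]$. If $I$ is divided into $b$ intervals $I_k$ of length $l\ge1$, then
$$\Phi_I(y)=\mathbb E_k\,\rho(kly)\Phi_{I_k}(y).$$
After a dilation, (2.4) gives $\|\Phi_I\|_2\le\frac12\max_k\|\Phi_{I_k}\|_2$. Iterate this starting from $I=B_T$. With $\alpha=\log2/\log b$ we obtain
$$\mathbb E_{y\in B_1}\|\mathbb E_{x\in B_T}\rho(xy)f(x)\|\le CT^{-\alpha}, \tag{2.5}$$
which is trivial when $T<1$. If instead $f$ takes values in $E(\omega[1-\eta,1+\eta])$ with $\omega\ne0$, rescaling gives the bound $C(|\omega|T)^{-\alpha}$.

*Step 3: summing the frequencies.* Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-1-\eta,1+\eta]$. Define a Schwartz function $k$ by
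$$\int k(u)e^{itu}\,du=\mathbf 1_{t>0}\,\big(\chi(t)-\chi((1+\eta)t)\big).$$
For $\omega=\pm(1+\eta)^m$ with $m\in\mathbb Z$, put $P_\omega=\int k(u)\rho(u/\omega)\,du$. Its range lies in $E(\omega[1-\eta,1+\eta])$, and $\|P_\omega(\rho(1)-1)\|\le C\min(1,|\omega|)$.

The sum of the $P_\omega$ over $|m|\le n$ telescopes to a difference of two uniformly bounded averaging operators. One tends strongly to the identity. The other, multiplied by $\rho(1)-1$, tends to zero in norm. The quantity to be estimated is therefore at most
$$C\sum_\omega\min(1,|\omega|)(|\omega|T)^{-\alpha}\le C'T^{-\alpha}.\qquad\square$$

*Proof for $\mathbb F=\mathbb Q_p$.* Fix $b=p^h\ge4$ with $\varepsilon_b\le1/2$. First suppose that $f$ takes values in
$$E_\chi=\{v:\rho(u)v=\chi(u)v\text{ for all }|u|\le b\},$$
where $\chi$ is a character with kernel $\mathbb Z_p$. For a ball $I\subset B_T$ of radius $l=p^n\ge1$, choose $x_I\in I$ and set
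$$\Phi_I(y)=\mathbf 1_{B_1}(y)\,\mathbb E_{x\in I}\rho((x-x_I)y)f(x).$$
This function is constant on balls of radius $1/l$.

A ball $I$ of radius $bl$ splits into $b$ balls $I_k$ of radius $l$. With $t_k=x_{I_k}-x_I$ and $|u|\le1/l$,
$$\Phi_I(y+u)=\mathbb E_k\,\chi(t_ku)\,\rho(t_ky)\Phi_{I_k}(y).$$
The pairing $\chi(tu)$ puts the cyclic groups $B_{bl}/B_l$ and $B_{1/l}/B_{1/(bl)}$ in duality. So (2.1) gives $\|\Phi_I\|_2\le\frac12\max_k\|\Phi_{I_k}\|_2$, and (2.5) follows as before.

In general, let $M_n$ be the average of $\rho$ over $p^n\mathbb Z_p$. Then $M_0(\rho(1)-1)=0$, and $M_n\to1$ strongly. The range of $M_n-M_{n-1}$ splits, by contractive projections, into at most $b$ eigenspaces of $p^{n-h}\mathbb Z_p/p^n\mathbb Z_p$. Each has the form $E_\chi$ for the representation $u\mapsto\rho(p^nu)$, so it contributes at most $C(p^nT)^{-\alpha}$. Sum over $n\ge1$. $\square$

## 3. Spreading almost invariance

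In Sections 3 and 4 we assume $r\ge2$, and we allow a real group $G$ to have infinite centre.

Let $A$ be a maximal split torus, taken connected in the real case. Let $\Sigma$ be its root system, which is irreducible, and let $\mathfrak g_\beta$ be the root spaces. Fix a basis of each root space, and let $\mathcal X$ be the union of these bases. We use the following standard facts.

* **(F1)** For a root vector $X$, we have $\ell(e^{uX})\le C\log(2+|u|)$, as one sees by conjugating with $A$.
* **(F2)** The groups $e^{\mathbb FX}$, $X\in\mathcal X$, generate $G$. In the $p$-adic case this is the Kneser–Tits property.
* **(F3)** For $a\in A$, $\ell(a)$ is comparable to $\max_\beta\log|\beta(a)|$, up to additive constants. If the centre is finite, then $G=\Omega A\Omega$ for some compact set $\Omega$.
* **(F4)** Every nonzero $X\in\mathfrak g_\beta$ belongs to an $\mathfrak{sl}_2$-triple $(X,H_\beta,X')$, where $H_\beta$ is the coroot and $X'\in\mathfrak g_{-\beta}$.

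Write $\lambda(g)\phi=\delta_g*\phi$. Fix a norm on $\mathfrak g$ and a small $w_0>0$. For $0\le s\le1$ define
$$|\phi|_0=\int_G|\phi|\,e^{s\ell},\qquad |\phi|_1=|\phi|_0+\sup_{0<\|W\|\le w_0}\frac{|\lambda(e^W)\phi-\phi|_0}{\|W\|}.$$
Constants below do not depend on $s$. We have
$$|\lambda(g)\phi|_0\le e^{s\ell(g)}|\phi|_0,\qquad|\lambda(g)\phi|_1\le Ce^{C\ell(g)}|\phi|_1. \tag{3.1}$$
For the second bound, use $e^Wg=ge^{\operatorname{Ad}(g^{-1})W}$ when $\|\operatorname{Ad}(g^{-1})W\|\le w_0$, and the triangle inequality otherwise.

A set of test functions is *bounded* if its members have a common compact support and are uniformly bounded, and in addition have uniformly bounded first derivatives (real case) or are bi-invariant under a common open subgroup ($p$-adic case).

A linear functional $c$ on test functions is *$s$-admissible* if there are $E\in\mathcal E$ and a linear map $\xi$ from test functions to $E$ such that
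$$\|\xi(\phi)\|\le|\phi|_0,\qquad|c(\lambda(g)\phi)|\le e^{s\ell(g)}\|\xi(\phi)\|\quad\text{for all }g,\phi. \tag{3.2}$$
Both maps extend continuously to $L^1(G,e^{s\ell})$. Put
$$\Delta(g)=\sup\{|c(\lambda(g)\phi-\phi)|:|\phi|_1\le1\}.$$
By (3.1),
$$\Delta(gh)\le Ce^{C\ell(h)}\Delta(g)+\Delta(h). \tag{3.3}$$
We call $c$ *$R$-invariant under $X$* if $\Delta(e^{uX})\le1/R$ for all $|u|\le R$.

Finally, two roots $\beta,\gamma$ are *adjacent* if they are not proportional, $\langle\beta,\gamma\rangle>0$, and $\beta+\gamma\notin\Sigma$.

**Lemma 3.1.** *Let $\beta,\gamma$ be adjacent, $0\ne X\in\mathfrak g_\beta$ and $Z\in\mathfrak g_\gamma$. There are $s_0,m,N_0>0$ such that, for $s\le s_0$ and $N\ge N_0$, every $s$-admissible functional that is $N^m$-invariant under $X$ is $N$-invariant under $Z$.*

*Proof.* We have $[X,Z]=0$ and $\gamma(H_\beta)>0$. By (F4), the vector $Y=[X',Z]/\gamma(H_\beta)\in\mathfrak g_{\gamma-\beta}$ satisfies $[X,Y]=Z$. Hence $\operatorname{Ad}(e^{-xX})Y=Y-xZ$. It follows that
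$$e^{xX}=g_{x,y}\,e^{W},\qquad\text{where}\quad g_{x,y}=e^{yY}e^{xX}e^{xyZ},\quad e^W=e^{-xyZ}e^{xyZ-yY}.$$
Since $\gamma$ and $\gamma-\beta$ are linearly independent, $Y$ and $Z$ lie in the Lie algebra of a unipotent subgroup. By the Baker–Campbell–Hausdorff formula, $W$ is a polynomial in the two variables $xy$ and $y$ that vanishes when the second variable is zero.

Take parameters $2\le N\le M\le T$ and put $S=M/T$. Suppose that $c$ is $T$-invariant under $X$. Let $|\phi|_1\le1$ and $|z|\le N$, and put $\phi_z=\lambda(e^{zZ})\phi-\phi$. Below, $D\ge1$ is a sufficiently large exponent depending only on $G,X,Y,Z$.

For $x\in B_T$ and $y\in B_S$, we have $\|W\|\le CSM^D$. Also $|\phi_z|_1\le CN^D$, by (F1) and (3.1). Invariance under $X$ gives
$$|c(\phi_z)-c(\lambda(e^{xX})\phi_z)|\le CN^D/T. \tag{3.4}$$
Provided $\|W\|\le w_0$, admissibility and (F1) give
$$|c(\lambda(e^{xX})\phi_z)-c(\lambda(g_{x,y})\phi_z)|\le CT^{Ds}SM^DN^D. \tag{3.5}$$
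We claim that
$$\big|\mathbb E_{y\in B_S}\mathbb E_{x\in B_T}\,c(\lambda(g_{x,y})\phi_z)\big|\le CT^{2Ds}(N/M)^\alpha. \tag{3.6}$$

Let $\rho$ be the translation representation on $E'=L^2(\mathbb F;E)\in\mathcal E$, given by $(\rho(v)F)(u)=F(u+v)$. Define a continuous map $f:B_T\to E'$ by
$$f(x)(u)=\mathbf 1_{B_{3M}}(u)\,\xi\big(\lambda(e^{uZ}e^{xX})\phi\big).$$
Then $\|f(x)\|\le CT^{Ds}M^{1/2}$. Put $\Psi_y=\mathbb E_x\lambda(e^{xX}e^{xyZ})\phi_z$. Since $X$ and $Z$ commute, for almost every $u\in B_M$ we have
$$\xi(\lambda(e^{uZ})\Psi_y)=\big[\mathbb E_x\,\rho(xy)(\rho(z)-1)f(x)\big](u).$$
Applying (3.2) with $g=e^{yY}e^{-uZ}$ gives
$$|c(\lambda(e^{yY})\Psi_y)|\le CT^{Ds}\|\xi(\lambda(e^{uZ})\Psi_y)\|.$$
Taking the quadratic mean over $u\in B_M$, we obtain
$$|c(\lambda(e^{yY})\Psi_y)|\le CT^{Ds}M^{-1/2}\big\|\mathbb E_x\,\rho(xy)(\rho(z)-1)f(x)\big\|_{E'}.$$
Now average over $y$ and apply Proposition 2.1. This proves (3.6).

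Choose $M=N^{1+3/\alpha}$ and $T=M^{2D+4}$. Define $m$ by $T=N^m$, and put $s_0=1/(2Dm)$. For large $N$ we have $\|W\|\le w_0$, and each of (3.4)–(3.6) is at most $CN^{-2}$. Thus $|c(\phi_z)|\le1/N$ for $N\ge N_0$. $\square$

**Lemma 3.2.** *The adjacency graph on $\Sigma$ is connected.*

*Proof.* Let $\beta,\gamma$ be neither proportional nor orthogonal. The roots in their plane form a system of type $A_2$, $B_2$, $BC_2$ or $G_2$. Roots on consecutive rays of this system make an acute angle. Their sum lies strictly between the two rays, so it is not a root. They are therefore adjacent, and $\beta,\gamma$ lie in one component.

Since $\Sigma$ is irreducible of rank at least $2$, every root has a partner that is neither proportional nor orthogonal to it. So proportional roots also lie in one component. Distinct components are thus orthogonal, and irreducibility leaves only one. $\square$

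**Proposition 3.3.** *There are $s_0,\theta>0$ with the following property. Let $s\le s_0$, and let $c$ be $s$-admissible and $R$-invariant under some $X\in\mathcal X$. Then for every bounded set $\mathcal B$ of test functions,*
$$|c(\phi)|\le C_{\mathcal B}R^{-\theta}\qquad\text{whenever }\phi\in\mathcal B\text{ and }\textstyle\int\phi=0.$$

*Proof.* We may assume that $R$ is large. By Lemma 3.2, any two roots, equal or not, are joined by a path of positive length. Finitely many applications of Lemma 3.1 show that $c$ is $R^{2\theta}$-invariant under every element of $\mathcal X$, for some fixed $\theta>0$.

By (F2) and Baire's theorem, each compact subset of $G$ consists of products of boundedly many elements $e^{uX}$, with $X\in\mathcal X$ and $u$ bounded. By (3.3), $\Delta\le CR^{-2\theta}$ on each compact set.

For small $\epsilon>0$, choose a test function $k_\epsilon\ge0$ of integral one, supported in $\exp\{\|W\|\le\epsilon\}$, with $|k_\epsilon|_1\le C/\epsilon$. For $\phi\in\mathcal B$ of integral zero,
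$$\phi*k_\epsilon=\int\phi(g)\,(\lambda(g)k_\epsilon-k_\epsilon)\,dg,\qquad|\phi*k_\epsilon-\phi|_0\le C_{\mathcal B}\,\epsilon.$$
Hence $|c(\phi)|\le C_{\mathcal B}(R^{-2\theta}/\epsilon+\epsilon)$. Take $\epsilon=R^{-\theta}$. $\square$

## 4. Decay of coefficients and strong property (T)

Following [dlS], a *two-step representation* consists of Banach spaces $V_0,V_1,V_2$ and strongly continuous maps $\pi_i:G\to B(V_i,V_{i+1})$, $i=0,1$, such that $\pi_1(g)\pi_0(h)$ depends only on $gh$. This operator is written $\pi(gh)$. Ordinary representations are a special case.

**Theorem 4.1.** *There are $s,\epsilon>0$, depending only on $G$ and $\mathcal E$, with the following property. For every two-step representation with $V_1\in\mathcal E$ and $\|\pi_i(g)\|\le Le^{s\ell(g)}$, there is $P\in B(V_0,V_2)$ such that*
$$\Big\|\pi(\psi*\delta_g*\phi)-\Big(\int\psi\Big)\Big(\int\phi\Big)P\Big\|\le C_{\mathcal B}L^2e^{-\epsilon\ell(g)} \tag{4.1}$$
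*for all $g\in A$ and all $\psi,\phi$ in a bounded set $\mathcal B$. The constant $C_{\mathcal B}$ does not depend on the representation. If the centre is finite, (4.1) holds for all $g\in G$.*

*Proof.* Normalize $L=1$. Fix $a\in A$, $\psi\in\mathcal B$, and unit vectors $v\in V_0$ and $w\in V_2^*$. For a large constant $C_1=C_1(\mathcal B)$, put
$$c(\phi)=C_1^{-1}e^{-s\ell(a)}\langle w,\pi(\psi*\delta_a*\phi)v\rangle,\qquad\xi(\phi)=\pi_0(\phi)v.$$
Since $\pi(\psi*\delta_a*\lambda(g)\phi)v=\pi_1(\psi*\delta_{ag})\xi(\phi)$, the functional $c$ is $s$-admissible.

Choose a root $\beta$ minimizing $|\beta(a)|$, and choose $X\in\mathcal X\cap\mathfrak g_\beta$. We have $ae^{uX}=e^{u\beta(a)X}a$. If $C_1$ is large enough, then for $|u\beta(a)|\le1$,
$$\Delta(e^{uX})\le C_1^{-1}\,|\psi*\delta_{e^{u\beta(a)X}}-\psi|_0\le|u\beta(a)|.$$
So $c$ is $|\beta(a)|^{-1/2}$-invariant under $X$. For $\phi\in\mathcal B$ with $\int\phi=0$, Proposition 3.3 and (F3) give
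$$\|\pi(\psi*\delta_a*\phi)\|\le C_{\mathcal B}\,e^{s\ell(a)}|\beta(a)|^{\theta/2}\le C'_{\mathcal B}\,e^{-\epsilon\ell(a)}, \tag{4.2}$$
once $s$ and $\epsilon$ are small enough.

The same bound holds when $\int\psi=0$ and $\phi\in\mathcal B$ is arbitrary. To see this, put $\check\psi(g)=\psi(g^{-1})$ and repeat the argument with the root $-\beta$ and
$$c'(\psi)=C_1^{-1}e^{-s\ell(a)}\langle w,\pi(\check\psi*\delta_a*\phi)v\rangle,\qquad\xi'(\psi)=\pi_1(\check\psi)^*w\in V_1^*.$$
This is allowed because $V_1^*\in\mathcal E$.

Fix a test function $\phi_0\ge0$ of integral one, and put $\Xi(a)=\pi(\phi_0*\delta_a*\phi_0)$. By (4.2),
$$\|\Xi(aa')-\Xi(a)\|\le Ce^{-\epsilon\ell(a)}$$
for $a'$ in any fixed compact subset of $A$. Modulo a compact subgroup, $A$ is $\mathbb R^r$ or $\mathbb Z^r$. Since $r\ge2$, two points of Euclidean norm in $[n,n+1]$ are joined by $O(n)$ bounded steps through points of norm at least $n-O(1)$. Hence $\Xi(a)$ converges exponentially fast to an operator $P$ as $a\to\infty$.

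Write each of $\psi$ and $\phi$ as a multiple of $\phi_0$ plus a function of integral zero. This gives (4.1) on $A$, with a smaller $\epsilon$. The last assertion follows from $G=\Omega A\Omega$, since translating a bounded set by $\Omega$ gives a bounded set. $\square$

For an ordinary representation, (4.1) gives $\pi(g)P=P\pi(g)=P$, and $Pv=v$ for invariant $v$. Thus $P$ is an equivariant projection onto $V^G$.

*Proof of Theorem B.* De la Salle's property $(*_{\mathcal E})$ asks for $s,t,C>0$ and probability measures $m_n$ supported in $\{\ell\le n\}$ with the following property. For every two-step representation as in Theorem 4.1, there is $P$ such that
$$\|\pi(m_n)-P\|\le CL^2e^{-tn},\qquad\|\pi(\delta_g*m_n*\delta_{g'})-\pi(m_n)\|\to0\quad(g,g'\in G).$$
The following facts are proved in [dlS].

* Property $(*_{\mathcal E})$ implies strong property (T) for $\mathcal E$, and is stable under finite products (§§1–2).
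* It holds for the non-Archimedean factors (Theorem 1.4).
* It passes from a product as in Theorem B to all its lattices, when $\mathcal E$ is stable under $E\mapsto L^2(\mu;E)$ (§5).

It remains to treat a real simple factor. For large $n$, take $m_n=\phi_0*\delta_{a_n}*\phi_0$, where $a_n\in A$ has $\ell(a_n)=n-O(1)$ and the support condition holds. For small $n$, take $m_n=\delta_e$. Both requirements follow from (4.1). $\square$

## 5. From decay to vanishing: proof of Theorem C

In the real case we may divide $G$ by its finite centre and replace $V$ by the vectors fixed by the centre. This preserves the hypothesis and the cohomology. Then $G$ has a torsion-free cocompact lattice $\Lambda$, by [Bor, BH] and Selberg's lemma.

Let $\mathcal M$ be the symmetric space or Bruhat–Tits building of $G$, with a base point $o$ and a $\Lambda$-invariant triangulation. Its simplicial chain complex $F_*$ is a resolution of $\mathbb Z$ by finitely generated free $\mathbb Z\Lambda$-modules. Fix a basis of simplices. Let $\mathrm{Bar}_j=\mathbb Z[\Lambda^{j+1}]$ be the bar resolution.

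Chain maps between resolutions are always taken to be equivariant and to preserve the augmentation. Any two are homotopic, and one defined up to some degree extends to all degrees. Fix chain maps $\iota:F\to\mathrm{Bar}$ and $\kappa:\mathrm{Bar}\to F$.

**Lemma 5.1.** *There is $C$ such that for each $n\ge2$ there is a chain map $\Phi_n:F\to F$ with the following property. In degrees at most $r-1$, each matrix entry $\sum_\gamma a_\gamma\gamma$ of $\Phi_n$ satisfies*
$$\sum_\gamma|a_\gamma|\le Cn^C,\qquad a_\gamma=0\ \text{ unless }\ \ell(\gamma)\ge n/C-C.$$

*Proof.* Let $K$ be the $(r-1)$-skeleton of $\mathcal M$. The boundary at infinity of $\mathcal M$ is a spherical building $\mathcal T$ of dimension $r-1$. As a simplicial complex it is $(r-2)$-connected, by the Solomon–Tits theorem. Since $\Lambda$ acts freely on $K$, induction over the skeleta gives an equivariant continuous map $\zeta:K\to\mathcal T$.

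By simplicial approximation, we may take $\zeta$ to be simplicial on an iterated barycentric subdivision of $K$. This can be done equivariantly because the action is free and cocompact. Give each simplex of $K$ the standard Euclidean metric $|u-u'|$. Then $\zeta$ is Lipschitz on each simplex for the Tits angle $\angle$, with a uniform constant.

Let $f_n(u)$ be the point at distance $n$ from $u$ on the geodesic ray from $u$ to $\zeta(u)$. The map $f_n$ is equivariant. In a CAT(0) space, the distance between asymptotic rays is nonincreasing. Two rays with the same origin and endpoints $\zeta,\zeta'$ are at distance at most $n\angle(\zeta,\zeta')$ at time $n$ [BrH, II.9.8]. So for $u,u'$ in one simplex of $K$,
$$d(f_n(u),f_n(u'))\le C+Cn|u-u'|. \tag{5.1}$$

Apply $O(\log n)$ barycentric subdivisions to $K$, so that the mesh is at most $1/n$. Each simplex is cut into at most $Cn^C$ pieces. Choose an equivariant map $\nu:\mathcal M\to\Lambda$ with $d(\nu(x)o,x)\le C$. Send a small simplex with vertices $u_0,\dots,u_j$, listed in barycentric order, to
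$$(\nu f_n(u_0),\dots,\nu f_n(u_j))\in\mathrm{Bar}_j.$$
Composed with subdivision, this defines a chain map $F\to\mathrm{Bar}$ in degrees at most $r-1$.

By (5.1), these tuples have diameter bounded independently of $n$. They therefore lie in a fixed finite set of $\Lambda$-orbits. The entries $\gamma$ of the tuples coming from a basis simplex satisfy $d(\gamma o,o)\ge n-C$. Compose with $\kappa$ and extend to higher degrees. $\square$

Let $C^j$ be the space of continuous $G$-equivariant maps $G^{j+1}\to V$. The complex $C^*$ computes $H^*_c(G,V)$. Let $\mathcal A^j=\operatorname{Hom}_\Lambda(F_j,V)$, which is a finite power of $V$ and hence a Banach space.

**Lemma 5.2.** *There are continuous cochain maps $\mathsf r:C^*\to\mathcal A^*$ and $\mathsf t:\mathcal A^*\to C^*$ such that:*

1. *$\mathsf t\mathsf r$ is homotopic to the identity by a continuous homotopy;*
2. *each matrix entry of $\Theta=\mathsf r\mathsf t$ has the form $\pi(\phi)$, with $\phi$ a test function.*

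*Proof.* Normalize $G/\Lambda$ to have volume one. Choose a test function $\chi\ge0$ with $\sum_{\gamma\in\Lambda}\chi(\gamma^{-1}g)=1$ for all $g$. For a $\Lambda$-equivariant map $c:\Lambda^{j+1}\to V$, define
$$(\operatorname{tr}c)(g_0,\dots,g_j)=\int_{G/\Lambda}\pi(g)\sum_{\gamma_0,\dots,\gamma_j}\ \prod_{i=0}^j\chi(\gamma_i^{-1}g^{-1}g_i)\ c(\gamma_0,\dots,\gamma_j)\,dg.$$
The integrand is right $\Lambda$-invariant, and $\operatorname{tr}$ is a continuous cochain map into $C^*$. Let $\operatorname{res}$ be restriction from $G$ to $\Lambda$. Put $\mathsf r=\iota^*\operatorname{res}$ and $\mathsf t=\operatorname{tr}\kappa^*$.

Unfolding the sum over $\gamma_0$ gives
$$(\operatorname{tr}c)(g_0,\dots,g_j)=\sum_{\gamma_1,\dots,\gamma_j}\pi(\phi_{\gamma_1,\dots,\gamma_j})\,c(e,\gamma_1,\dots,\gamma_j),$$
where $\phi_{\gamma_1,\dots,\gamma_j}(g)=\chi(g^{-1}g_0)\prod_{i\ge1}\chi(\gamma_i^{-1}g^{-1}g_i)$. These are test functions, and only finitely many are nonzero. Test functions are stable under translations and finite sums, so (2) follows.

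For $x\in G/\Lambda$ and $h\in G$, let $\mu_h^x=\sum_{k\in x}\chi(k^{-1}h)\delta_k$. This is a finitely supported probability measure, and $\mu^{gx}_{gh}=g\mu^x_h$. Extending $c\in C^j$ multilinearly to measures, we have
$$(\operatorname{tr}\operatorname{res}c)(g_0,\dots,g_j)=\int_{G/\Lambda}c(\mu^x_{g_0},\dots,\mu^x_{g_j})\,dx.$$
The prism operator
$$(hc)(g_0,\dots,g_{j-1})=\sum_{i=0}^{j-1}(-1)^i\int_{G/\Lambda}c(g_0,\dots,g_i,\mu^x_{g_i},\dots,\mu^x_{g_{j-1}})\,dx$$
is a continuous homotopy between $\operatorname{tr}\operatorname{res}$ and the identity. Since $\iota\kappa$ is also homotopic to the identity, (1) follows. $\square$

*Proof of Theorem C.* Consider the cochain map $Q=\Theta\,\Phi_n^*\,\Theta$ on $\mathcal A^*$. In degrees at most $r-1$, each of its entries is a sum of boundedly many terms
$$\sum_\gamma a_\gamma\,\pi(\psi)\pi(\gamma)\pi(\phi).$$
Here $\psi,\phi$ belong to a fixed finite set, and the $a_\gamma$ are as in Lemma 5.1. By the decay hypothesis, these terms tend to zero in norm as $n\to\infty$. Fix $n$ such that $\|Q\|\le1/2$ in degrees at most $r-1$.

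Let $c\in C^j$ be a cocycle with $j<r$. Then $w=\sum_{k\ge0}Q^k\mathsf rc$ is a cocycle, and $\mathsf rc=w-Qw$. Since $\Phi_n^*$ and $\mathsf t\mathsf r$ are homotopic to the identity, $\mathsf tQ$ is homotopic to $\mathsf t$. Therefore
$$[c]=[\mathsf t\mathsf rc]=[\mathsf tw]-[\mathsf tQw]=0.$$

For degree $r$, give $B=d\mathcal A^{r-1}$ the complete quotient norm $\|b\|'=\inf\{\|v\|:dv=b\}$. Then $\|Qb\|'\le\frac12\|b\|'$. The homotopies above give $\Theta-Q\Theta=dh'+h'd$ with $h'$ bounded. For $b\in B$ it follows that
$$\|\Theta b\|'\le\tfrac12\|\Theta b\|'+\|h'\|\,\|b\|.$$
Thus $\|\Theta b\|'\le2\|h'\|\|b\|$, and so $\Theta$ maps the closure $\overline B$ into $B$. If $c\in C^r$ is a limit of coboundaries, then $\mathsf rc\in\overline B$, and $[c]=[\mathsf t\Theta\mathsf rc]=0$. Hence $H^r_c(G,V)$ is Hausdorff. $\square$

## 6. Proof of Theorem A

**The group $G$.** If $V^G=0$, then $P=0$ in Theorem 4.1. So Theorem C applies.

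**Induction.** Let $\Gamma<G$ be a lattice. Choose a Borel $\Gamma$-equivariant map $\nu:G\to\Gamma$ such that $\mathcal D=\nu^{-1}(e)$ contains $UU$ for some compact neighbourhood $U$ of $e$. If $\Gamma$ is cocompact, take $\mathcal D$ relatively compact. Otherwise $G$ is real, since $p$-adic lattices are cocompact. In that case take a Dirichlet domain centred at $e$ for a left-invariant Riemannian metric.

Let $I$ be the space of measurable $f:G\to V$ with $f(\gamma x)=\pi(\gamma)f(x)$ and finite $L^2(\mathcal D;V)$ norm. The group $G$ acts on $I$ by right translation. We have $I\in\mathcal E$ and $I^G\cong V^\Gamma=0$. If $\pi$ is isometric, so is this action. If $\Gamma$ is cocompact and $\|\pi(\gamma)\|\le Le^{s\ell(\gamma)}$, then $g$ acts with norm at most $CLe^{s\ell(g)}$. In both cases the result for $G$ applies to $I$.

For an equivariant cochain $c:\Gamma^{j+1}\to V$, put
$$\tilde c(g_0,\dots,g_j)(x)=\mathbb E_{u_0,\dots,u_j\in U}\ c\big(\nu(xg_0u_0),\dots,\nu(xg_ju_j)\big).$$
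This commutes with the differentials. It defines a continuous $G$-equivariant cochain with values in $I$, provided that
$$\int_{\mathcal D}\|c(\nu(xg_0),\dots,\nu(xg_j))\|^2\,dx\quad\text{is locally bounded in }(g_0,\dots,g_j). \tag{6.1}$$

Conversely, a continuous equivariant cochain $b:G^{j+1}\to I$ determines a locally integrable $\Gamma$-equivariant function $b^\flat:G^{j+1}\to V$, by the almost-everywhere identity
$$b^\flat(xg_0,\dots,xg_j)=b(g_0,\dots,g_j)(x).$$
Averaging $b^\flat$ over $\gamma_0U\times\dots\times\gamma_jU$ defines a cochain map back to the bar complex of $\Gamma$. It sends $\tilde c$ to $c$, because $UU\subset\mathcal D$. Thus a cocycle $c$ satisfying (6.1) is a coboundary whenever $\tilde c$ is.

**Cocompact lattices.** Here (6.1) always holds, and $c\mapsto\tilde c$ is continuous. So $H^j(\Gamma,V)$ injects continuously into $H^j_c(G,I)$ in every degree. This proves part 1, and part 2 for cocompact lattices.

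**Non-uniform lattices.** Let $\pi$ be isometric. We use three known results.

* The group $\Gamma$ has a classifying space with finitely many cells in each dimension. This follows from arithmeticity and [BoS]. Let $F_*$ now denote the cellular chain complex of its universal cover.
* For $2\le j\le r-1$, every cycle $z\in F_{j-1}$ bounds a chain whose $\ell^1$-norm is bounded by a fixed polynomial in $\|z\|_1$. This is the theorem of Leuzinger and Young [LY]; see also [BS1, §6].
* The word length of $\Gamma$ satisfies $\ell_\Gamma\le C(1+\ell)$ [LMR], and $\int_{\mathcal D}\ell(x)^k\,dx<\infty$ for all $k$. Even an exponential moment is finite [dlS, §5].

Construct a chain map $\kappa$ from the bar resolution of $\Gamma$ to $F_*$, one degree at a time. Use shortest edge paths in degree one, and fillings of least $\ell^1$-norm in higher degrees. For $j\le r-1$, induction shows that $\|\kappa(\gamma_0,\dots,\gamma_j)\|_1$ is bounded by a polynomial in $\sum_i\ell_\Gamma(\gamma_0^{-1}\gamma_i)$.

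Every class in $H^j(\Gamma,V)$ has a representative $c=a\circ\kappa$ with $a\in\operatorname{Hom}_\Gamma(F_j,V)$. Since $\pi$ is isometric, $c$ has polynomial growth when $j<r$. For $x\in\mathcal D$ and $g$ in a compact set, the Dirichlet property gives $\ell(\nu(xg))\le C(1+\ell(x))$. Hence (6.1) holds, and $H^j(\Gamma,V)=0$ for $j<r$.

Finally, we prove that $H^r(\Gamma,V)$ is Hausdorff, using ultrapowers as in [BS2]. Put $\mathcal A^j=\operatorname{Hom}_\Gamma(F_j,V)$. Since $H^0(\Gamma,V)=H^1(\Gamma,V)=0$, the map $d:\mathcal A^0\to\mathcal A^1$ is bounded below. So an ultrapower $V^\omega\in\mathcal E$ has no invariant vectors, and $H^{r-1}(\Gamma,V^\omega)=0$ by what we have just proved.

Suppose that $d\mathcal A^{r-1}$ is not closed. Then there is a bounded sequence $v_n\in\mathcal A^{r-1}$, at distance $1$ from $\ker d$, with $dv_n\to0$. It defines a cocycle with values in $V^\omega$ that is not a coboundary. This is a contradiction. $\square$

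**Remarks.**

1. Simple connectedness is not needed in the $p$-adic case. The image $G^+$ of the simply connected cover is open, normal and of finite index. Theorem 4.1 splits off $V^{G^+}$, and Theorem A applies to the complement. Trivial coefficients have no $G^+$-cohomology in positive degrees, because $G^+$ acts on the building with compact stabilizers and a simplex as strict fundamental domain. Restriction to $G^+$ is injective on cohomology, and induction from lattices is unchanged.
2. Real groups must be taken connected, already for unitary coefficients. An antiholomorphic isometry reverses the Kähler class, which produces degree-two cohomology with coefficients in a sign character.
3. The range $j<r$ cannot be enlarged in general, since the Steinberg representation of a $p$-adic group has cohomology in degree $r$. Some hypothesis on $V$ is also necessary. On the subspace of $L^1(G)$ of functions with integral zero, the cocycle $g\mapsto\lambda(g)\phi_0-\phi_0$ is not a coboundary.

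## References

[BBBS] Saar Bader, Shaked Bader, U. Bader, R. Sauer, *Fixed point properties and cohomology of Banach representations of arithmetic groups*, arXiv:2609.24951.

[BFGM] U. Bader, A. Furman, T. Gelander, N. Monod, *Property (T) and rigidity for actions on Banach spaces*, Acta Math. 198 (2007).

[BS1] U. Bader, R. Sauer, *Higher Kazhdan property and unitary cohomology of arithmetic groups*, arXiv:2308.06517.

[BS2] U. Bader, R. Sauer, *Higher property T and below-rank phenomena of lattices*, arXiv:2511.20192.

[Bor] A. Borel, *Compact Clifford–Klein forms of symmetric spaces*, Topology 2 (1963).

[BH] A. Borel, G. Harder, *Existence of discrete cocompact subgroups of reductive groups over local fields*, J. Reine Angew. Math. 298 (1978).

[BoS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).

[BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.

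[Bou] J. Bourgain, *Vector-valued Hausdorff–Young inequalities and applications*, Lecture Notes in Math. 1317, Springer, 1988.

[BF] N. Brady, B. Farb, *Filling-invariants at infinity for manifolds of nonpositive curvature*, Trans. Amer. Math. Soc. 350 (1998).

[BrH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[CJOW] J. Chang, Y. Jiao, A. Osękowski, L. Wu, *A variation norm Carleson theorem for Walsh–Fourier series in UMD spaces*, arXiv:2611.40923.

[dlS] M. de la Salle, *Strong property (T) for higher-rank lattices*, Acta Math. 223 (2019).

[La] V. Lafforgue, *Propriété (T) renforcée banachique et transformation de Fourier rapide*, J. Topol. Anal. 1 (2009).

[Li] B. Liao, *Strong Banach property (T) for simple algebraic groups of higher rank*, arXiv:1301.1861.

[LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).

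[LS1] T. de Laat, M. de la Salle, *Strong property (T) for higher rank simple Lie groups*, arXiv:1401.3611.

[LS2] T. de Laat, M. de la Salle, *Actions of higher rank groups on uniformly convex Banach spaces*, arXiv:2303.01405.

[LY] E. Leuzinger, R. Young, *Filling functions of arithmetic groups*, Ann. of Math. 193 (2021).

[O1] I. Oppenheim, *Vanishing of cohomology with coefficients in representations on Banach spaces of groups acting on buildings*, Comment. Math. Helv. 92 (2017).

[O2] I. Oppenheim, *Banach property (T) for $\mathrm{SL}_n(\mathbb Z)$ and its applications*, Invent. Math. 234 (2023).

[Y] J. Yao, *Strong Banach property (T) for $\mathrm{SL}_3(\mathbb R)$*, arXiv:2611.30842.
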